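\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf{1}}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\dev}{dev}

\title[The Franz-Parisi Area and Efficient Tests]{The Franz-Parisi Area Determines \\ the Optimal Error of Efficient Tests}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Franz-Parisi (FP) criterion predicts that a detection task is hard when the area under an annealed FP curve is bounded. Chen, Misiakiewicz, Zadik and Zhang (2025) related this criterion to Statistical Query lower bounds and asked what the area means algorithmically. We give an answer that concerns all polynomial-time algorithms. Consider any symmetric task with bounded per-sample likelihood ratio and bounded FP area. We prove that if no efficient test has vanishing error, then after an arbitrarily small constant amount of noise the FP prediction is exact. Every efficient algorithm behaves as if the likelihood ratio were its low-degree truncation, thresholding this truncation is optimal, and the FP area equals one plus the computational $\chi^2$-divergence. The hypothesis is also necessary.

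The proof is an unconditional black-box reduction, which turns any algorithm that deviates from the prediction into a test with vanishing error. It loses only a factor $1+\eps$ in signal strength, so it applies up to sharp thresholds. For instance, linear spectral statistics in the spiked Wigner model and cycle counts in the stochastic block model are optimal efficient tests throughout the subcritical phase if and only if strong detection is hard there.
\end{abstract}

\maketitle

\section{Introduction}

Many high-dimensional testing problems can be solved by exhaustive search in regimes where no efficient test is known. Several methods predict where these regimes begin. Statistical physics uses the Franz-Parisi potential \cite{FP}, while statistics and computer science use low-degree polynomials \cite{Hop} and Statistical Query (SQ) algorithms.

A line of recent work shows that these methods agree with each other. Bandeira et al.\ \cite{BAH} introduced the FP criterion and matched it with low-degree hardness in Gaussian additive models. Chen, Misiakiewicz, Zadik and Zhang \cite{CMZZ} optimized the criterion and matched it with SQ hardness, which is in turn tied to low-degree hardness \cite{BBH}. Versions for estimation were proved in \cite{TWZ,FJSW}.

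We recall the criterion. A signal $u$ is drawn from a prior $\pi$, and one must decide whether $m$ independent samples come from $\PP_u$ or from a null distribution $\QQ$. Put $L_u=d\PP_u/d\QQ$ and $\chi(u,v)=\langle L_u,L_v\rangle_\QQ-1$. We add a parameter $\rho\in[0,1]$, the probability that a sample is kept and not replaced by a null sample.

\begin{definition}[FP area, after \cite{CMZZ}]
Let $G$ be a finite group acting on the signals and preserving $\pi$. Set
\[
\Area_\rho(q)=\inf_A\ \E_{u,v\sim\pi}\big[(1+\rho^2\chi(u,v))^m\,\ind_A\big],
\]
where $A$ ranges over the $G^2$-invariant events with $\pi^{\otimes2}(A)\ge1-q^{-2}$. The task is $(q,m,\eps)$-GFP hard if $\Area_1(q)\le1+\eps$.
\end{definition}

All of the equivalences above compare one restricted model of computation with another. None says anything about a general efficient algorithm. The authors of \cite{CMZZ} close by asking whether the area has an algorithmic interpretation, and whether its annealed form is fundamental.

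Two obstacles limit any answer. An unconditional lower bound against polynomial time would separate $\mathsf{P}$ from $\mathsf{NP}$. Moreover, the general conjecture that low-degree hardness implies computational hardness is false \cite{HW,BHJK,Mao}. So the prediction is sometimes wrong. The question that remains is how it can be wrong. Could an efficient algorithm beat it by a little, or for a small fraction of the inputs?

\subsection{Main Contributions}
We show that this cannot happen. The prediction is either exactly right or fails completely.

\begin{theorem}[Informal, see Theorems \ref{thm:red} and \ref{thm:main}]
Consider a symmetric task with bounded per-sample likelihood ratio and bounded FP area. Suppose that no efficient test has vanishing error. Then the following hold for every fixed $\rho<1$.
\begin{itemize}
\item Every efficient test or estimator performs as it would if the likelihood ratio were equal to its low-degree truncation.
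\item The best trade-off between the two types of error is obtained by thresholding this truncation.
\item The FP area equals $1$ plus the $\chi^2$-divergence computed over efficient statistics.
\end{itemize}
\end{theorem}

Thus a qualitative hardness assumption, with no numbers in it, forces the exact value of the optimal error. We obtain the following consequences.
\begin{enumerate}
\item \emph{An unconditional dichotomy.} There is a single noise level $\rho_*$ such that the FP prediction is exact below it and efficient strong detection is possible above it, at least along a subsequence of problem sizes (Corollary \ref{cor:dich}).
\item \emph{Optimal tests up to sharp thresholds.} We determine the optimal efficient test in the spiked Wigner model and in the sparse stochastic block model, assuming only that strong detection is hard below the spectral threshold (Section \ref{sec:ex}).
\item \emph{Annealed versus quenched.} Whenever strong detection is statistically impossible, the quenched partition function of the noisy task is close in $L^1$ to its low-degree part. No bound on its second moment is needed (Corollary \ref{cor:it}).
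\end{enumerate}
We do not prove that any task is hard, and we do not locate $\rho_*$. What we prove is that nothing else about efficient detection in the FP-hard region is left undetermined.

The closest earlier results are the following two. Moitra and Wein \cite{MW} showed that linear spectral statistics are optimal in the spiked Wigner model, assuming a strengthened, quantitative low-degree conjecture. Related conjectures have since been used for other problems, see for example \cite{Li}. Our results replace that assumption by hardness of strong detection. Their observation that a test attaining the low-degree second moment must be optimal reappears in Corollary \ref{cor:sat}.

Nagda and Raghavendra \cite{NR} showed, under the planted clique hypothesis, that no efficient test for planted clique has a larger advantage than low-degree polynomials. We use their idea of smoothing a given test and removing its low-degree part. For earlier self-amplification results see \cite{HS}. The planted clique hypothesis leaves a polynomial amount of room in the signal strength. At a sharp threshold there is only a factor $1+\eps$, and then the low-degree part of a bounded test need not be integrable enough under the planted law. We replace it by a resummed polynomial with bounded fourth moment, and we amplify by reverse hypercontractivity. Unconditional results for particular families of tests are proved in \cite{HKK}.

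\section{Setting and Definitions}

Tasks are indexed by $n$, with $m\le n^{O(1)}$ and $\sup_u\|L_u\|_\QQ<\infty$ for each $n$. Write $Q=\QQ^{\otimes m}$ and $\PP_{u,\rho}=\rho\PP_u+(1-\rho)\QQ$. Let $P_\rho$ be the joint law of $u\sim\pi$ and $Y\sim\PP_{u,\rho}^{\otimes m}$. Norms and inner products refer to $Q$, and $\|\cdot\|=\|\cdot\|_2$.

A \emph{test} is a randomized algorithm with output in $[0,1]$. We identify it with its mean output $f(Y)$. Its \emph{error} on $P_\rho$ is $\E_Qf+1-\E_{P_\rho}f$. An algorithm is \emph{efficient} if it is a randomized circuit of polynomial size. We assume that $\QQ$ can be sampled efficiently, and we ignore the rounding of real numbers.

\begin{definition}
The task $P_\rho$ is \emph{hard} if no efficient test achieves strong detection, that is, has error tending to $0$, along an infinite set of $n$.
\end{definition}

For $U\subseteq[m]$ let $f_U(Y)$ be the mean of $f$ when the samples outside $U$ are redrawn from $\QQ$. The orthogonal components of $f$ are
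\begin{equation}\label{eq:ES}
f^{=k}=\sum_{|S|=k}\sum_{U\subseteq S}(-1)^{|S\setminus U|}f_U .
\end{equation}
A function has \emph{degree} at most $D$ if $f^{=k}=0$ for $k>D$. Equivalently, it is a sum of functions of $D$ samples. For complex $z$ put $T_zf=\sum_kz^kf^{=k}$. For $z\in[0,1]$, this operator redraws each sample with probability $1-z$.

For a function $\phi$ of the signal with $|\phi|\le1$, define the truncated likelihood ratio
\[
\cL^{\le D}_{\rho,\phi}(Y)=\E_{u\sim\pi}\Big[\phi(u)\sum_{|S|\le D}\prod_{i\in S}\rho\,(L_u(Y_i)-1)\Big].
\]
We omit $\phi$ when $\phi=1$. If $p$ has degree at most $D$, then $\E_{P_\rho}[\phi(u)p(Y)]=\langle\cL^{\le D}_{\rho,\phi},p\rangle$. Moreover,
\[
\|\cL^{\le D}_{\rho,\phi}\|^2=\E\Big[\phi(u)\phi(v)\sum_{k\le D}\binom mk\rho^{2k}\chi(u,v)^k\Big].
\]
Put $\Gamma_D=\|\cL_1^{\le D}\|^2$. For even $D$ the inner sum is nonnegative, by Taylor's theorem and $\chi\ge-1$. Hence
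\begin{equation}\label{eq:norm}
\|\cL^{\le D}_{\rho,\phi}\|^2\le\|\cL_\rho^{\le D}\|^2\le\Gamma_D\qquad(D\text{ even}).
\end{equation}
The \emph{deviation} of an algorithm from the low-degree prediction is
\[
\dev_{\rho,D}(f)=\sup_{|\phi|\le1}\Big|\E_{P_\rho}[\phi(u)f(Y)]-\langle\cL^{\le D}_{\rho,\phi},f\rangle\Big| .
\]
The choice $\phi=1$ describes testing. Other choices describe the estimation of $\phi(u)$.

\begin{definition}\label{def:finite}
A task has \emph{finite FP area} if $a_k=\lim_n\binom mk\E\chi^k$ exists for every $k$ and $\sum_ka_k<\infty$. We then write $\sA(\rho)=\sum_k\rho^{2k}a_k$.
\end{definition}

The next lemma justifies the name. It uses the correlation assumption of \cite{CMZZ}, namely that $\sum_{g,g'\in G}\chi(gu,g'v)^k\ge0$ for all $u,v,k$.

\begin{lemma}\label{lem:area}
Suppose that $L_u\le\Lambda$ for all $u$ and that the correlation assumption holds. Then
\[
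\|\cL_\rho^{\le D}\|^2-q^{-2}(1+m\Lambda)^D\ \le\ \Area_\rho(q)\ \le\ \|\cL_\rho^{\le D}\|^2+\rho^{2D}\Area_1(q).
\]
\end{lemma}
\begin{proof}
For an invariant event $A$ put $b_k(A)=\binom mk\E[\chi^k\ind_A]$. The assumption gives $b_k(A)\ge0$ and $b_k(A^c)\ge0$. Also $b_k(A^c)\le q^{-2}\binom mk\Lambda^k$, because $|\chi|\le\Lambda$. The area over $A$ is $\sum_k\rho^{2k}b_k(A)$. Split this sum at $k=D$ and take the infimum.
\end{proof}

So if such a task is $(q,m,O(1))$-GFP hard with $q=n^{\omega(1)}$ and $\Lambda$ constant, then along a subsequence it has finite FP area, and $\Area_\rho(q)\to\sA(\rho)$ for all $\rho<1$. Our theorems use only Definition \ref{def:finite}, and not the correlation assumption.

\section{Main Results}

\subsection{The Assumption}
\begin{assumption}\label{ass}
The task has the following two properties.
\begin{enumerate}
\item There is a constant $\Lambda\ge1$ with $L_u\le\Lambda$ for all $u$.
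\item There is a random map $\tau$ of the sample space, which can be drawn and applied efficiently, that preserves $\QQ$ and sends each $\PP_u$ to $\PP_{\tau(u)}$, where $\tau(u)\sim\pi$ for every fixed $u$.
\end{enumerate}
\end{assumption}
The second property holds when rotations, sign changes or permutations act transitively on the signals. Gaussian additive models do not literally have the first property, but they reduce to tasks that do (Section \ref{sec:gam}).

\subsection{The reduction}
Our first theorem is non-asymptotic and assumes no hardness.

\begin{theorem}\label{thm:red}
There is a universal constant $C$ with the following property. Let Assumption \ref{ass} hold, let $\rho\in(0,1)$ and $\eps\in(0,1/4]$, and let $D$ be an even integer with
\[
D\ \ge\ \frac{C\Lambda}{(1-\rho)^{22}}\cdot\frac{\log(1/\eps)}{\log(e/\rho)} .
\]
There is an oracle algorithm $\mathcal B$ that makes at most $(3m)^{2D}\eps^{-C\Lambda/(1-\rho)}$ non-adaptive calls to a test, with polynomial overhead per call. For every test $f$, at least one of the following holds.
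\begin{enumerate}
\item[(a)] $\dev_{\rho,D}(f)\le10\sqrt{\Gamma_{2D}}\;\eps$.
\item[(b)] With oracle $f$, the algorithm $\mathcal B$ has error at most $3\eps$ on $P_1$.
\end{enumerate}
\end{theorem}

The algorithm $\mathcal B$ is uniform, and it accesses the task only by sampling $\QQ$ and $\tau$. The proof is in Appendix \ref{app:red}.

\subsection{Exactness in the hard phase}
Call a task \emph{explicit} if one can efficiently sample $\pi$ and evaluate $L_u$.

\begin{theorem}\label{thm:main}
Suppose that a task satisfies Assumption \ref{ass}, has finite FP area, and that $P_1$ is hard. Fix $\rho\in(0,1)$ and put $\epsilon_D=\rho^D\sqrt{\sA(1)}$.
\begin{enumerate}
\item For every efficient test $f$ and every fixed $D$,
\[
\limsup_n\,\dev_{\rho,D}(f)\le\epsilon_D .
\]
\item For every efficient test $f$, every $t\ge0$ and every fixed $D$,
\[
\E_{P_\rho}f-t\,\E_Qf\ \le\ \E_Q(\cL_\rho^{\le D}-t)_++\epsilon_D+o(1).
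\]
If the task is explicit, an efficient test achieves at least $\E_Q(\cL_\rho^{\le D}-t)_+-\epsilon_D-o(1)$.
\item Let $h$ range over efficient real statistics that are bounded uniformly in $n$. Then
\[
\sup_h\ \limsup_n\ \big(2\,\E_{P_\rho}h-\E_Qh^2\big)\ \le\ \sA(\rho).
\]
If the task is explicit, equality holds, also with $\liminf$ in place of $\limsup$.
\end{enumerate}
\end{theorem}

The proof is in Appendix \ref{app:main}. For fixed $n$, the supremum of $2\E_{P_\rho}h-\E_Qh^2$ over all bounded $h$ is $1+\chi^2(P_\rho\|Q)$. Part (3) therefore identifies the FP area with the computational counterpart of this quantity. The optimal test in part (2) draws polynomially many signals from the prior, averages their truncated likelihood ratios, and compares the result with $t$.

\begin{remark}\label{rem:nec}
The hardness hypothesis is necessary, up to the loss in $\rho$. Part (1) gives $\E_{P_\rho}f\le\sqrt{\sA(\rho)\,\E_Qf}+o(1)$ for every efficient $f$, so it implies that $P_\rho$ is hard.
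\end{remark}

\begin{corollary}[Dichotomy]\label{cor:dich}
Suppose that a task satisfies Assumption \ref{ass} and has finite FP area. There is $\rho_*\in[0,1]$ such that the conclusions of Theorem \ref{thm:main} hold for every $\rho<\rho_*$, while for every $\rho\in(\rho_*,1]$ an efficient test achieves strong detection on $P_\rho$ along an infinite set of $n$.
\end{corollary}

In examples it is enough to find one statistic that attains the area.

\begin{corollary}\label{cor:sat}
In the setting of Theorem \ref{thm:main}, let $h$ be a bounded, efficient, deterministic statistic with $\liminf_n(2\E_{P_\rho}h-\E_Qh^2)\ge\sA(\rho)-\delta^2$. Then every efficient test satisfies $\limsup_n|\E_{P_\rho}f-\langle h,f\rangle|\le\delta$.
\end{corollary}

With polynomially large noise, the prediction holds to any polynomial precision.

\begin{corollary}\label{cor:poly}
Under the hypotheses of Theorem \ref{thm:main}, let $\rho\le n^{-c}$ with $c>0$ fixed. For every $K$ there is a constant $D$ such that every efficient test has $\dev_{\rho,D}(f)\le n^{-K}$ for all large $n$.
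\end{corollary}

The three corollaries are proved in Appendix \ref{app:cor}.

\section{Examples}\label{sec:ex}

\subsection{Gaussian additive models}\label{sec:gam}
Here one observes $Y=X_u+Z$ or $Y=Z$, with $Z$ standard Gaussian in polynomial dimension. Suppose that $\|X_u\|=R\le n^{O(1)}$ and that an efficiently samplable orthogonal map sends every $X_u$ to a fresh draw from the prior.

\begin{lemma}\label{lem:gam}
There is a task satisfying Assumption \ref{ass} with these properties.
\begin{enumerate}
\item $m\chi(u,v)=\langle X_u,X_v\rangle+o(1)$ uniformly in $u,v$, and $m\to\infty$.
\item If the Gaussian model is hard, then $P_1$ is hard.
\item The normalized sum of the samples is standard Gaussian under $Q$. Under $P_\rho$ it is within total variation distance $o(1)$ of $\rho X_u+Z$.
\end{enumerate}
\end{lemma}

Consider now the spiked Wigner model $Y=\frac\lambda nxx^\top+W$. The matrix $W$ is symmetric Gaussian, with variance $1/n$ off the diagonal and $2/n$ on it. The vector $x$ is uniform among vectors with $\|x\|^2=n$ that have $\lfloor\kappa n\rfloor$ nonzero entries of equal size, for a fixed $\kappa\in(0,1]$. When $\kappa$ is small, exhaustive search achieves strong detection for some $\lambda<1$ \cite{BMV}. Let $\Phi$ be the standard normal distribution function and put $\sigma^2=-\frac12\log(1-\lambda^2)$.

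\begin{theorem}\label{thm:wig}
The following are equivalent.
\begin{enumerate}
\item The model is hard for every $\lambda<1$.
\item For every $\lambda<1$ and $\alpha\in(0,1)$, every efficient test with Type I error at most $\alpha$ has power at most $\Phi(\Phi^{-1}(\alpha)+\sigma)+o(1)$.
\end{enumerate}
\end{theorem}
The bound in (2) is attained by a linear spectral statistic \cite{JO,CL}.

\subsection{The stochastic block model}
Fix $k\ge2$, $d>0$ and $-1/(k-1)<\lambda<1$. The signal is a uniformly random balanced labeling $u:[n]\to[k]$. One observes $m=\lfloor dn/2\rfloor$ independent edges. Under $\QQ$ an edge is uniform in $[n]^2$, and
\[
L_u(i,j)=1+\lambda\,(k\ind\{u_i=u_j\}-1).
\]
Efficient detection is conjectured to fail below the Kesten-Stigum threshold $d\lambda^2=1$ \cite{DKMZ}. For large $k$, inefficient detection is possible below it \cite{BMNN}.

Put $\mu_j=d^j/(2j)$ and $\delta_j=(k-1)\lambda^j$. Let $N_1,N_2,\dots$ be independent Poisson variables with means $\mu_j$, and set $\ell=\prod_{j\ge1}(1+\delta_j)^{N_j}e^{-\mu_j\delta_j}$.

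\begin{theorem}\label{thm:sbm}
Fix $k$ and $d$. The following are equivalent.
\begin{enumerate}
\item The model is hard for every $\lambda$ with $d\lambda^2<1$.
\item For every such $\lambda$ and every $t\ge0$, every efficient test has power minus $t$ times Type I error at most $\E(\ell-t)_++o(1)$.
\end{enumerate}
Tests based on counting short cycles come arbitrarily close to the bound in (2).
\end{theorem}

\subsection{Non-Gaussian components, single-index models and convex truncation}
In these examples from \cite{CMZZ}, the signal is uniform on the unit sphere or on $\{\pm n^{-1/2}\}^n$, and
\[
\chi(u,v)=\sum_{j\ge s^*}\nu_j^2\langle u,v\rangle^j,
\]
where $s^*$ is the generative exponent. Suppose that the one-dimensional model is fixed and has bounded likelihood ratio. This holds, for instance, for truncation to a slab of fixed Gaussian volume. Then Assumption \ref{ass} holds. Since $\sum_j\nu_j^2\le\Lambda$, and $\sqrt n\langle u,v\rangle$ converges to a standard normal with all moments, we obtain two cases.

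If $m=o(n^{s^*/2})$, then $\sA\equiv1$. Hardness of strong detection then implies that, for every fixed $\rho<1$, no efficient test has a non-vanishing advantage.

If $s^*=2$ and $m/n\to\kappa$ with $2\kappa\nu_2^2<1$, then $\sA(\rho)=(1-2\rho^2\kappa\nu_2^2)^{-1/2}$. Under the same hypothesis, Theorem \ref{thm:main} gives the optimal test and the value of the computational $\chi^2$-divergence.

The proofs for this section are in Appendix \ref{app:ex}.

\section{Discussions on the FP area and the assumptions}

\subsection{Why an annealed quantity suffices}
The likelihood ratio $dP_\rho/dQ$ of the data is a quenched partition function. Its second moment, the full annealed quantity, can diverge even when detection is impossible. The next statement shows that the low-degree part still describes it.

\begin{corollary}\label{cor:it}
Let Assumption \ref{ass} hold, and let $\rho,\eps,D$ be as in Theorem \ref{thm:red}. If the data have total variation distance less than $1-3\eps$ under $P_1$ and $Q$, then
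\[
\big\|dP_\rho/dQ-\cL_\rho^{\le D}\big\|_1\le20\sqrt{\Gamma_{2D}}\;\eps .
\]
\end{corollary}
\begin{proof}
Alternative (b) of Theorem \ref{thm:red} is impossible. Apply (a) to the indicator that $dP_\rho/dQ$ exceeds $\cL_\rho^{\le D}$, and use that both functions have mean one.
\end{proof}

\subsection{Necessity of the assumptions}
\emph{The noise cannot be removed.} Let $u$ be uniform in $\mathbb F_2^n$. A sample is a pair $(a,b)$ with $a$ uniform, where $b=\langle a,u\rangle$ under $\PP_u$ and $b$ is uniform under $\QQ$. Take $m=n+1$. Assumption \ref{ass} holds and $\chi(u,v)=\ind\{u=v\}$. The full second moment is at most $3$, so the task is hard, and $\sA\equiv1$. Yet Gaussian elimination has power $1$ and Type I error at most $1/2$. So Theorem \ref{thm:main} fails at $\rho=1$.

\emph{Symmetry cannot be removed from Theorem \ref{thm:red}.} In the same example take $m=n^2$, and move half of the prior mass to a signal with $\PP_u=\QQ$. Every test has error at least $1/2$, and $\Gamma_D=1+o(1)$ for fixed $D$. Exhaustive search has advantage $1/2-o(1)$ for every fixed $\rho>0$. For this test and small $\eps$, both alternatives fail.

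Assumption \ref{ass} enters parts (1) and (2) of Theorem \ref{thm:main} only through Lemma \ref{lem:contig}, apart from the efficiency of the optimal test. So part (1) and the upper bound in part (2) hold for any task with finite FP area that satisfies the conclusion of that lemma.

\section{Conclusion}
For symmetric tasks, the FP area gives the exact performance of efficient algorithms wherever strong detection is hard. We leave three questions open.
\begin{enumerate}
\item \emph{(Unbounded likelihoods)} Can the bound on $L_u$ be replaced by a moment condition?
\item \emph{(Samples in place of noise)} Does the theorem hold when one compares $m$ clean samples with $(1+\eps)m$ clean samples?
\item \emph{(Estimation)} Is there a similar dichotomy for estimation in regimes where detection is easy?
\end{enumerate}

\appendix

\section{Two properties of noise}

\subsection{Polynomial approximation in $L^4$}
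Truncating $T_rf$ approximates it well in $L^2$. When $r$ is close to $1$, the truncation can have an exponentially large fourth moment. We avoid this by a resummation. Complex noise operators go back to work such as \cite{Wei}, and they are combined with conformal maps on the hypercube in \cite{EI}. We need a version for arbitrary product spaces.

\begin{lemma}\label{lem:complex}
If $z$ is in the convex hull of $\{1\}\cup\{|z|\le1/7\}$, then $\|T_zf\|_4\le\|f\|_4$ for all complex $f\in L^4(Q)$.
\end{lemma}
\begin{proof}
The operator $T_z$ is a product of operators that each act on one sample. By Fubini's theorem we may take $m=1$. Write $f=a+b$ with $a$ constant and $\E b=0$. Then
\[
J(z):=\E|a+zb|^4-|a|^4=2|a|^2\,\E|zb|^2+\E\big(|a+zb|^2-|a|^2\big)^2 .
\]
Put $M=|a|^2\E|b|^2+\E|b|^4$. For $|z|\le1$, the triangle inequality gives $J(z)\le10|z|^2M$. Next, $|b|^4\le2(|a+b|^2-|a|^2)^2+8|a|^2|b|^2$, so $M\le\frac92J(1)$. Hence $J(z)\le J(1)$ for $|z|\le1/7$. Since $J$ is convex, this inequality extends to the convex hull.
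\end{proof}

\begin{lemma}\label{lem:jackson}
Let $r\in(0,1)$, $\eta\in(0,1/2]$ and $D\ge C(1-r)^{-21}\log(1/\eta)/\log(e/r)$, where $C$ is a universal constant. There are explicit weights $w_0,\dots,w_D\in[0,1]$, depending only on $r$ and $D$, such that for all $f$,
\[
\Big\|T_rf-\sum_{k\le D}w_kf^{=k}\Big\|_4\le\eta\,\|f\|_4 .
\]
\end{lemma}
\begin{proof}
Assume that $\|f\|_4=1$. Suppose first that $r\le1/49$. Cauchy's estimate and Lemma \ref{lem:complex} give $\|f^{=k}\|_4\le7^k$. With $w_k=r^k$, the error is at most $\sum_{k>D}r^{k/2}\le r^{D/2}\le\eta$.

Now let $r>1/49$, and put $\varphi(\zeta)=1-(1-\zeta)^{1/20}$ for $|\zeta|<1$. Write $(1-\zeta)^{1/20}=se^{i\vartheta}$, so that $s\le2^{1/20}$ and $|\vartheta|\le\pi/40$. If $s\le1$, then $\varphi(\zeta)=(1-s)+s(1-e^{i\vartheta})$ with $|1-e^{i\vartheta}|\le1/7$. If $s>1$, then $|\varphi(\zeta)|\le s-1+|\vartheta|\le1/7$. In both cases Lemma \ref{lem:complex} applies.

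So $\zeta\mapsto T_{\varphi(\zeta)}f$ is analytic on the unit disc and bounded by $1$ in $L^4$. Its Taylor coefficients therefore have norm at most $1$. Since $\varphi(0)=0$, the $j$-th coefficient is a combination of $f^{=0},\dots,f^{=j}$.

Put $\beta=(1-r)^{20}$, so that $\varphi(1-\beta)=r$. Truncate the Taylor series at order $D$ and evaluate it at $1-\beta$. The error is at most $\beta^{-1}e^{-\beta D}\le\eta$. The weight $w_k$ is the corresponding truncation of $\varphi^k$. The Taylor coefficients of $\varphi$ are nonnegative, so $0\le w_k\le r^k$.
\end{proof}

\subsection{Amplification}
The following is a case of reverse hypercontractivity \cite{MOS}. We include a proof.

\begin{lemma}\label{lem:rev}
Let $\nu$ be a probability measure, let $\theta\in(0,1)$ and put $s=\theta/4$. Let $S$ redraw each coordinate from $\nu$ with probability $\theta$. For every bounded $\psi\ge0$ with positive mean, $\E(S\psi)^{-s}\le1/\E\psi^s$, where expectations are under $\nu^{\otimes m}$.
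\end{lemma}
\begin{proof}
By monotone convergence we may assume that $\psi$ is bounded away from zero. Let $m=1$ and normalize $\E\psi=1$. We claim that $H(x)=((1-\theta)x+\theta)^{-s}+x^s$ is concave. The inequality $H''\le0$ reads
\[
(1+s)(1-\theta)^2x^{2-s}\le(1-s)\big((1-\theta)x+\theta\big)^{2+s}.
\]
The AM--GM inequality with weights $\frac{2-s}{2+s}$ and $\frac{2s}{2+s}\le\frac\theta4$ gives $((1-\theta)x+\theta)^{2+s}\ge16^s(1-\theta)^2x^{2-s}$. Also $16^s\ge\frac{1+s}{1-s}$ for $0\le s\le1/4$. This proves the claim. Jensen's inequality gives $\E(S\psi)^{-s}+\E\psi^s\le H(1)=2$, so the product of the two terms is at most $1$.

For $m>1$ write $S=S_1S'$ and put $\bar\psi=(\E_{y_1}\psi^s)^{1/s}$. The reverse Minkowski inequality gives $\E_{y_1}(S'\psi)^s\ge(S'\bar\psi)^s$. By the case $m=1$, we get $\E_{y_1}(S\psi)^{-s}\le(S'\bar\psi)^{-s}$. Now apply the induction hypothesis to $\bar\psi$.
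\end{proof}

\begin{lemma}\label{lem:amp}
Let Assumption \ref{ass} hold. Let $r\in(0,1)$, $\theta=(1-r)/\Lambda$ and $\eps\in(0,1/4]$. Suppose that a test with output in $\{0,1\}$ accepts with probability at most $2\eps^{15/\theta}$ under $Q$, and at least $\eps^2$ under $P_r$. Then $R=\lceil\eps^{-13/\theta}\rceil$ calls to it give a test with error at most $3\eps$ on $P_1$.
\end{lemma}
\begin{proof}
Repeat the following $R$ times independently, and accept if any call accepts. Redraw each sample from $\QQ$ with probability $1-r$, apply one random map $\tau$ to all samples, and call the test. The Type I error is at most $4\eps^{2/\theta}\le\eps$.

Let $\psi$ be the acceptance probability of the last two steps, so that one round accepts with probability $T_r\psi(Y)$. Fix $u$ and put $\nu=\PP_{u,r}$. By symmetry, $\psi$ has mean at least $\eps^2$ under $\nu^{\otimes m}$.

The noise kernel on one sample is $K(y,\cdot)=r\delta_y+(1-r)\QQ$. Since $\nu\le\Lambda\QQ$, we can write $K=(1-\theta)K'+\theta\nu$ for a Markov kernel $K'$. Because $K$ sends $\PP_u$ to $\nu$, so does $K'$. With $S$ and $s$ as in Lemma \ref{lem:rev}, we have $T_r\psi=(K')^{\otimes m}S\psi$. Jensen's inequality, that lemma, and $\psi^s\ge\psi$ give
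\[
\E_{\PP_u^{\otimes m}}(T_r\psi)^{-s}\le\E_{\nu^{\otimes m}}(S\psi)^{-s}\le\eps^{-2}.
\]
By Markov's inequality, $T_r\psi(Y)\ge\eps^{3/s}=\eps^{12/\theta}$ with probability at least $1-\eps$. On this event all $R$ rounds reject with probability at most $e^{-1/\eps}\le\eps$.
\end{proof}

\section{Proofs of main theorems}

Throughout, $r=\sqrt\rho$ and $\theta=(1-r)/\Lambda$. Given a test $f$ and an even $D$, take the weights of Lemma \ref{lem:jackson} and set
\[
p=\sum_{k\le D}w_kf^{=k},\qquad g=T_rf-p .
\]
The next lemma says that a deviation makes $g$ large with noticeable probability under the planted law.

\begin{lemma}\label{lem:key}
If $\|g\|_4\le\eta\le1$, then for every $t>0$,
\[
\dev_{\rho,D}(f)\le\sqrt{\Gamma_{2D}}\,\Big(\eta+t+3\sqrt{P_r(|g|>t)}\Big).
\]
\end{lemma}
\begin{proof}
We have $\E_{P_\rho}[\phi f]=\E_{P_r}[\phi\,T_rf]$ and $\langle\cL^{\le D}_{\rho,\phi},f\rangle=\langle\cL^{\le D}_{r,\phi},T_rf\rangle$. The two right-hand sides agree if $T_rf$ is replaced by $p$. So by \eqref{eq:norm},
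\[
\dev_{\rho,D}(f)=\sup_\phi\big|\E_{P_r}[\phi g]-\langle\cL^{\le D}_{r,\phi},g\rangle\big|\le\E_{P_r}|g|+\sqrt{\Gamma_D}\,\eta .
\]
The function $p^2$ has degree at most $2D$, and $\|p\|_4\le2$. Hence
\[
\E_{P_r}p^2=\langle\cL_r^{\le2D},p^2\rangle\le4\sqrt{\Gamma_{2D}} .
\]
As $0\le T_rf\le1$, this gives $(\E_{P_r}g^2)^{1/2}\le3\Gamma_{2D}^{1/4}$. By Cauchy--Schwarz, $\E_{P_r}|g|\le t+3\Gamma_{2D}^{1/4}\sqrt{P_r(|g|>t)}$. Finally, $1\le\Gamma_D\le\Gamma_{2D}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:red}}\label{app:red}
Put $\eta=\eps^{15/\theta}$. The lower bound on $D$ allows us to apply Lemma \ref{lem:jackson}, so $\|g\|_4\le\eta\le\eps^2$.

By \eqref{eq:ES}, the value $g(Y)$ is a linear combination of $T_rf(Y)$ and the values $f_U(Y)$ with $|U|\le D$. Each of these is the mean of one call to the test, on an input made from $Y$ and null samples. The absolute values of the coefficients sum to at most $W=2(3m)^D$. Choosing a term with probability proportional to the absolute value of its coefficient gives an unbiased estimate of $g(Y)$ bounded by $W$. By Hoeffding's inequality, $\lceil2W^2\eps^{-2}\log(2/\eta)\rceil$ calls give an estimate $\hat g$ that is within $\eps$ of $g(Y)$ with probability at least $1-\eta$.

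Consider the test that accepts when $|\hat g|>2\eps$. Under $Q$ it accepts with probability at most $(\eta/\eps)^4+\eta\le2\eta$. Let $\mathcal B$ be its amplification by Lemma \ref{lem:amp}. The number of calls is as stated.

If $P_r(|g|>3\eps)\le4\eps^2$, then Lemma \ref{lem:key} with $t=3\eps$ gives (a). Otherwise the test accepts under $P_r$ with probability at least $4\eps^2(1-\eta)\ge\eps^2$, and Lemma \ref{lem:amp} gives (b). \qed

\subsection{Proof of Theorem \ref{thm:main}}\label{app:main}
Theorem \ref{thm:red} alone would give vanishing error only in slightly superpolynomial time. We remove this loss first. Call a sequence of functions \emph{estimable} if an efficient algorithm computes it to within $o(1)$, with failure probability $o(1)$, uniformly in the input.

\begin{lemma}\label{lem:contig}
Suppose that Assumption \ref{ass} holds and $P_1$ is hard. Let $r<1$. If an estimable sequence tends to $0$ in probability under $Q$, then it does so under $P_r$.
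\end{lemma}
\begin{proof}
Otherwise, thresholding the estimate gives an efficient test with Type I error $o(1)$, whose power under $P_r$ is bounded below along a subsequence. Apply Lemma \ref{lem:amp} with $\eps\to0$ so slowly that its hypotheses hold and $R\le n$. The result contradicts hardness.
\end{proof}

\emph{Part (1).} We first show that
\begin{equation}\label{eq:goal}
\liminf_{D\to\infty,\ D\text{ even}}\ \limsup_n\ \dev_{\rho,D}(f)=0 .
\end{equation}
Suppose not. Write $g_D$ for $g$. By Lemma \ref{lem:jackson}, $\|g_D\|_4\le\eta_D$, where $\eta_D\to0$ and $\eta_D$ does not depend on $n$. Also $\limsup_n\Gamma_{2D}\le\sA(1)$. By Lemma \ref{lem:key}, there are $t,\delta>0$ such that $\limsup_nP_r(|g_D|>2t)>\delta$ for all large even $D$.

Fix such a $D$ and put $\xi=1/\log n$. Interpolate $z\mapsto T_zf$ at the points $0,\xi,\dots,D\xi$ by a polynomial of degree $D$, and let $\tilde f_k$ be its coefficient of $z^k$. It is a combination of the functions $T_{j\xi}f$ with coefficients $O_D(\xi^{-k})$. Since $\|T_zf-\sum_{k\le D}z^kf^{=k}\|\le z^{D+1}$ for $z\in[0,1]$, we have $\|\tilde f_k-f^{=k}\|=O_D(\xi)$. Put
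\[
\tilde g_D=T_rf-\sum_{k\le D}w_k\tilde f_k .
\]
For fixed $D$, the difference $g_D-\tilde g_D$ is estimable and tends to $0$ in $L^2(Q)$. By Lemma \ref{lem:contig} it tends to $0$ in probability under $P_r$. Hence $\limsup_nP_r(|\tilde g_D|>t)>\delta$.

The coefficients of $\tilde g_D$ are polylogarithmic in $n$. So we can choose an increasing sequence $n_D$ such that, at $n=n_D$, three things hold:
\begin{itemize}
\item $\|\tilde g_D\|\le2\eta_D$;
\item $P_r(|\tilde g_D|>t)>\delta$;
\item $n$ calls to $f$ estimate $\tilde g_D$ to within $1/\log n$, with failure probability at most $1/n$.
\end{itemize}
The sequence that equals $\tilde g_D$ at $n=n_D$, and zero at other $n$, is estimable and contradicts Lemma \ref{lem:contig}. This proves \eqref{eq:goal}.

For any $D$ and any even $D'>D$, orthogonality and \eqref{eq:norm} give
\begin{equation}\label{eq:tail}
\|\cL^{\le D'}_{\rho,\phi}-\cL^{\le D}_{\rho,\phi}\|\le\rho^D\|\cL_{1,\phi}^{\le D'}\|\le\epsilon_D+o(1).
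\end{equation}
Together with \eqref{eq:goal}, this proves part (1).

\emph{Part (2).} By part (1), $\E_{P_\rho}f-t\E_Qf$ is within $\epsilon_D+o(1)$ of $\langle\cL_\rho^{\le D}-t,f\rangle$. Since $0\le f\le1$, the upper bound follows.

For an explicit task, let $\hat\cL_D$ be the estimate of $\cL_\rho^{\le D}$ obtained by replacing $\pi$ with the empirical law of $\lceil n(1+m\Lambda)^D\rceil$ independent signals. It is efficient, and $\E_Q(\hat\cL_D-\cL_\rho^{\le D})^2\le1/n$. The test $f=\ind\{\hat\cL_D>t\}$ satisfies
\[
\langle\cL_\rho^{\le D}-t,f\rangle\ge\E_Q(\cL_\rho^{\le D}-t)_+-n^{-1/2}.
\]
Now apply part (1) to this test.

\emph{Part (3).} Let $h$ be efficient with $|h|\le M$. Apply part (1) to $(h+M)/(2M)$, and use $\E_Q\cL_\rho^{\le D}=1$. This gives
\begin{equation}\label{eq:sq}
\Big|2\E_{P_\rho}h-\E_Qh^2-\|\cL_\rho^{\le D}\|^2+\E_Q(h-\cL_\rho^{\le D})^2\Big|\le4M\epsilon_D+o(1).
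\end{equation}
Letting $n\to\infty$ and then $D\to\infty$ proves the upper bound.

For the lower bound, fix $D_1$ and let $h$ be $\hat\cL_{D_1}$ clipped to $[-M,M]$. By Lemma \ref{lem:four} below, $\|\cL_\rho^{\le D_1}\|_4^2$ is bounded by a constant $C_1$ that does not depend on $n$. So clipping changes $\cL_\rho^{\le D_1}$ by at most $C_1/M$ in $L^2$. With \eqref{eq:tail} we obtain, for every even $D>D_1$,
\[
\limsup_n\big(\E_Q(h-\cL_\rho^{\le D})^2\big)^{1/2}\le\epsilon_{D_1}+C_1/M .
\]
Insert this in \eqref{eq:sq}. Let $D\to\infty$, then $M\to\infty$, and then $D_1\to\infty$. \qed

\begin{lemma}\label{lem:four}
If $L_u\le\Lambda$ and the FP area is finite, then each component of $\cL_1^{\le D}$ is bounded in $L^4(Q)$ as $n\to\infty$, for fixed $D$.
\end{lemma}
\begin{proof}
The $k$-th component is $\sum_{|S|=k}H(Y_S)$, where $H=\E_u(L_u-1)^{\otimes k}$. Let $\mu=m\QQ$. Fix any $k-j$ arguments of $H$. The squared $L^2(\mu^{\otimes j})$ norm in the other arguments is at most
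\[
\Lambda^{2k}m^j\,\E|\chi|^j\le\Lambda^{2k}\big(m^{2j}\,\E\chi^{2j}\big)^{1/2}.
\]
This is bounded, because $\binom m{2j}\E\chi^{2j}$ is bounded and $|\chi|\le\Lambda$.

Expand the fourth power over sets $S_1,\dots,S_4$. A term vanishes unless every index that occurs lies in at least two sets. The number of intersection patterns depends only on $k$. Each pattern contributes at most the integral of $\prod_{a=1}^4|H(y_{S_a})|$ with respect to $\mu$ in every variable.

Integrate out the variables that occur in exactly two factors. By Cauchy--Schwarz, this replaces each of the two factors by its $L^2(\mu)$ norm in that variable. The fourth factor is now uniformly bounded, and we discard it. Every remaining variable occurs in at least two of the other three factors. Repeat the step and discard the third factor. Finally apply Cauchy--Schwarz to the first two.
\end{proof}

\subsection{Proofs of the corollaries}\label{app:cor}
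For Corollary \ref{cor:dich}, let $\rho_*$ be the supremum of the $\rho\in[0,1]$ for which $P_\rho$ is hard. Note that $P_0$ is hard. The claim for $\rho>\rho_*$ holds by definition. For $\rho<\rho_*$, choose $\rho'>\rho$ with $P_{\rho'}$ hard. The task $P_{\rho'}$ satisfies Assumption \ref{ass} and has finite FP area. Applying the proof above to it, with noise parameter $\rho/\rho'$, gives \eqref{eq:goal}. The rest of the proof uses only \eqref{eq:goal}.

For Corollary \ref{cor:sat}, let $|h|\le M$. Inequality \eqref{eq:sq} gives $\limsup_n\|h-\cL_\rho^{\le D}\|^2\le\delta^2+4M\epsilon_D$. Combine this with part (1) of Theorem \ref{thm:main} and let $D\to\infty$.

For Corollary \ref{cor:poly}, apply Theorem \ref{thm:red} with $\eps=n^{-K-1}$. A constant $D$ suffices, and $\mathcal B$ is efficient. By hardness, (b) holds for only finitely many $n$. \qed

\section{Details of examples and proofs}\label{app:ex}

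\begin{proof}[Proof of Lemma \ref{lem:gam}]
Take $m=\lceil n^2(1+R)^4\rceil$ and $\QQ=N(0,I)$. Let $\PP_u$ be $N(X_u/\sqrt m,I)$ conditioned on $\langle X_u,y\rangle\le\sqrt m$. The conditioning removes mass at most $e^{-cn^2}$. It changes the likelihood ratio by at most $e^{-cn^2}$ in $L^2(\QQ)$, and it ensures $L_u\le3$ for large $n$. The orthogonal symmetry is preserved. Furthermore,
\[
m\chi(u,v)=m\big(e^{\langle X_u,X_v\rangle/m}-1\big)+o(1)=\langle X_u,X_v\rangle+o(1).
\]

Given an observation $Y$ of the Gaussian model, draw standard Gaussians $Z_1,\dots,Z_m$ with average $\bar Z$. The vectors $Y/\sqrt m+Z_i-\bar Z$ have law $Q$ under the null. Under the planted law they are within total variation distance $o(1)$ of $P_1$. This proves (2).

Under $P_\rho$, up to total variation distance $o(1)$, the normalized sum is $(B/m)X_u+Z$ with $B\sim\mathrm{Bin}(m,\rho)$. Its distance from $\rho X_u+Z$ is at most $R\,\E|B/m-\rho|\le1/n$. This proves (3).
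\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wig}]
Statement (2) clearly implies (1). Assume (1). Fix $\lambda<\lambda'<1$ and put $\rho=\lambda/\lambda'$. Apply Lemma \ref{lem:gam} to the model with parameter $\lambda'$, using signed permutations as the symmetry.

In standardized coordinates the overlap is $\lambda'^2\langle x,x'\rangle^2/(2n)$. The variable $\langle x,x'\rangle/\sqrt n$ converges with all moments to a standard normal $N$. Hence the FP area is finite, and
\[
\sA(\rho)=\E\,e^{\lambda^2N^2/2}=(1-\lambda^2)^{-1/2}=e^{\sigma^2}.
\]
By Lemma \ref{lem:gam}(3), any test or statistic for the model with parameter $\lambda$ can be applied to $P_\rho$, with the same asymptotic behavior.

We use the following known fact \cite{JO,CL}. For $\lambda<1$ there is an efficiently computable linear spectral statistic $s$ that converges in law to $N(0,1)$ under the null and to $N(\sigma,1)$ under the planted model. Put $h=\min(e^{\sigma s-\sigma^2/2},M)$. Then $\lim_n(2\E_{P_\rho}h-\E_Qh^2)$ tends to $e^{\sigma^2}$ as $M\to\infty$. Corollary \ref{cor:sat} and the bound $\langle h,f\rangle\le t\,\E_Qf+\E_Q(h-t)_+$ show that the power is at most
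\[
t\alpha+\E\big(e^{\sigma N-\sigma^2/2}-t\big)_++o(1)
\]
for every $t\ge0$. The minimum over $t$ is $\Phi(\Phi^{-1}(\alpha)+\sigma)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sbm}]
Statement (2) with $t=1$ implies (1), since $\E(\ell-1)_+<1$. Assume (1). Assumption \ref{ass} holds with $\Lambda=k$ and vertex permutations. Noise replaces $\lambda$ by $\rho\lambda$. So the model with parameter $\lambda$ is the noisy version $P_\rho$ of a hard model with parameter $\lambda'=\lambda/\rho$, for some $\rho<1$.

Let $n_{ab}$ be the number of vertices with labels $a$ under $u$ and $b$ under $v$. For the model with parameter $\lambda'$,
\[
n\,\chi(u,v)=\lambda'^2\sum_{a,b}\frac{(n_{ab}-n/k^2)^2}{n/k^2}.
\]
The sum is Pearson's statistic for a random table with fixed margins. It converges to a chi-squared variable with $(k-1)^2$ degrees of freedom. All moments converge, since hypergeometric variables are sub-Gaussian. Hence the FP area is finite, and
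\[
\sA(\rho)=(1-d\lambda^2)^{-(k-1)^2/2}=\exp\Big(\sum_j\mu_j\delta_j^2\Big)=\E\ell^2 .
\]

Let $C_j$ count the cycles of length $j$, where loops have length $1$ and double edges have length $2$. For fixed $J$, the counts $C_1,\dots,C_J$ converge to independent Poisson variables. Their means are $\mu_j$ under the null and $\mu_j(1+\delta_j)$ under the planted law. This is the standard factorial moment computation of \cite{MNS,BMNN}: the tilt of a $j$-cycle is the trace of the $j$-th power of the label transition matrix, which is $1+\delta_j$.

Put $h=\min\big(\prod_{j\le J}(1+\delta_j)^{C_j}e^{-\mu_j\delta_j},M\big)$. As $M\to\infty$ and then $J\to\infty$, the limit in $n$ of $2\E_{P_\rho}h-\E_Qh^2$ tends to $\E\ell^2$. Corollary \ref{cor:sat} now gives (2). Thresholding the product comes arbitrarily close to the bound.
\end{proof}

\end{document}
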